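\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{main}{Theorem}
\newtheorem{mainprop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\SB}{S_B}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sh}{sh}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\bigskip\noindent{\bf #1}\smallskip\noindent}

\begin{document}

\title{The size of a minimal Darboux atlas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the least number of Darboux charts covering a closed connected
symplectic manifold is the larger of two numbers: the least number of smooth
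balls covering it, and the lower bound imposed by volume. This answers a
question of Rudyak and Schlenk.
\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$,
and let $\mu$ be the measure defined by $\omega^n/n!$. A \emph{Darboux ball of
capacity $a$} in $M$ is the image of a symplectic embedding of
$B^{2n}(a)=\{z\in\RR^{2n}\mid \pi|z|^2<a\}$. Its volume is $a^n/n!$.
Rudyak and Schlenk \cite{RS} posed the following problem.

\begin{quote}
\emph{Find the least number $\SB(M,\omega)$ of Darboux balls whose union is $M$.}
\end{quote}

There are two visible obstructions to a small covering. The first is
topological: one needs at least $\B(M)$ balls, where $\B(M)$ is the least number
of open sets diffeomorphic to $\RR^{2n}$ that cover $M$. The second comes from
volume. Let $\gamma(M,\omega)$ be the supremum of the volumes of Darboux balls
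in $M$, which is determined by the Gromov width. The members of an open covering
of $M$ must overlap, so one needs at least
\[
\Gamma(M,\omega)=\left\lfloor \frac{\mu(M)}{\gamma(M,\omega)}\right\rfloor+1
\]
balls. Thus $\SB(M,\omega)\ge\lambda(M,\omega):=\max\{\B(M),\Gamma(M,\omega)\}$.

Developing an idea of Gromov, Rudyak and Schlenk proved that
\[
\SB(M,\omega)\le\max\{2n+1,\Gamma(M,\omega)\},
\]
and they asked whether $\SB=\lambda$ always holds. Their bound settles the case
$\lambda\ge 2n+1$, and to our knowledge it has not been improved since. Two
examples show what it leaves open.

\smallskip
1) If $M$ is simply connected, then $\B(M)=n+1$, so the upper and lower bounds
can differ by $n$. Mossa and Placini \cite{MP} determined $\SB$ for most compact
Hermitian symmetric spaces, but for the quadric of complex dimension $n$ they
obtain only $n+1\le\SB\le2n+1$.

\smallskip
2) For the product of two spheres of equal area, $\lambda=3$. A covering by four
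Darboux balls, due to Schlenk, is reported in \cite{MP}, where the existence of
a covering by three is left open.

\medskip
We answer the question in full.

\begin{main}\label{t:1}
Every closed connected symplectic manifold satisfies
\[
\SB(M,\omega)=\max\{\B(M),\Gamma(M,\omega)\}.
\]
\end{main}

Neither the shape of the covering sets nor the equality of their sizes plays a
role in the proof.

\begin{main}\label{t:2}
Let $n\ge2$, and let $U_1,\dots,U_k$ be non-empty connected open subsets of $M$
such that
\[
k\ge\B(M)\qquad\text{and}\qquad \mu(U_1)+\dots+\mu(U_k)>\mu(M).
\]
Then there are Hamiltonian diffeomorphisms $\phi_1,\dots,\phi_k$ of $M$ with
$M=\phi_1(U_1)\cup\dots\cup\phi_k(U_k)$.
\end{main}

\noindent{\bf Remarks. 1.}
Theorem~\ref{t:2} implies Theorem~\ref{t:1} for $n\ge2$. Indeed, for $k=\lambda$
there is a Darboux ball of volume greater than $\mu(M)/k$, and we take every
$U_j$ to be this ball. For surfaces, $\SB=\B$ by \cite[Corollary~5.3]{RS}.

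\smallskip
{\bf 2.} If the $U_j$ are diffeomorphic to balls, then both hypotheses of
Theorem~\ref{t:2} are necessary.

\smallskip
{\bf 3.} Theorem~\ref{t:2} also answers the other two questions raised in
\cite{RS}; see Section~\ref{s:var}.

\medskip
The number $\B(M)$ is almost a homotopy invariant. Let $\cat M$ be the least
number of open sets, each contractible in $M$, that cover $M$. By
\cite[Proposition~1]{RS}, which rests on work of Singhof \cite{Si},
\begin{equation}\label{e:cat}
n+1\le\cat M\le\B(M)\le 2n+1,
\end{equation}
and $\cat M<\B(M)$ is possible only if $n\ge2$, $\pi_1(M)\ne1$, $\cat M=n+1$ and
$\B(M)=n+2$. Our construction excludes this possibility in dimension four.

\begin{mainprop}\label{p:1}
If $n=2$, then $\B(M)=\cat M$.
\end{mainprop}

Hence $\SB=\max\{\cat M,\Gamma\}$ whenever $n\le2$, or $\pi_1(M)=1$, or
$\cat M\ge n+2$. We do not decide whether $\B(M)=\cat M$ in the remaining case.
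Theorems~\ref{t:1} and~\ref{t:2} do not depend on this.

\medskip
Section~\ref{s:four} proves Theorem~\ref{t:2} for $k\ge4$. By \eqref{e:cat},
this leaves only the case $n=2$, $k=3$, which is treated in
Section~\ref{s:three} together with Proposition~\ref{p:1}.
Section~\ref{s:var} determines some related covering numbers, and
Section~\ref{s:ex} contains examples.

\section{Proof of Theorem~\ref{t:2} for $k\ge4$}\label{s:four}

\noindent{\bf Idea of the proof.}
Think of the indices $j$ as colours. In \cite{RS} each colour covers a disjoint
union of small cubes, and dimension theory then forces $2n+1$ colours. We use
cubes only three times in succession. One colour covers a region except for the
walls between its cubes. A second covers these walls except for a set of
codimension two, and a third leaves a set $P$ of codimension three. We then show
that a fourth colour can cover all of $P$ at once, provided that $P$ lies in a
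smooth ball assigned to this colour. The reason is that the track of $P$ under a
generic Hamiltonian flow lies in symplectic submanifolds of codimension two,
and along such submanifolds one can slide at any speed.

Several ingredients have well-known models. Moving small cubes into a large
ball is the idea of Gromov used in \cite{RS}, and permuting them goes back to
Katok \cite{Ka}. Handing the high-dimensional cells of one set over to the other
sets is in the spirit of Singhof \cite{Si}, and Step~4 imitates Stallings'
engulfing \cite{St}. The rapid rotation in Step~3 is a Hamiltonian form of the
twisting in Gromov's $h$-principle for isosymplectic embeddings, see
\cite[Chapter~12]{EM}. For related squeezing results see \cite{Gu,BO,GZ}.

\medskip
From now on $n\ge2$. For an open set $O\subset M$, let $\Ham(O)$ be the group of
time-one maps of time-dependent Hamiltonians with compact support in $O$. We
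write $\xi f$ for the derivative of $f$ along a vector field $\xi$, and
$\{f,g\}=X_fg$. Submanifolds are embedded but need not be closed. A
\emph{Darboux cube} is the image of $[-a,a]^{2n}$ under a symplectic embedding
defined near this cube.

An \emph{open ball} is an open set diffeomorphic to $\RR^{2n}$, and a
\emph{closed ball} is a smoothly embedded closed $2n$-disc. By the disc theorem
\cite{Pa}, any closed ball in a connected manifold can be carried onto any other
by a compactly supported isotopy. A connected open set contains closed balls of
almost its full volume: fill most of it with finitely many disjoint closed
balls, and join these by thin tubes along a tree.

\step{Step 1. Thin sets and general position}

Let $r\in\{1,2,3\}$. A subset of $M$ has \emph{class $r$} if it is covered by
countably many sets, each of which is defined in some Darboux chart by the first
$r$ of the equations
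\[
x_1=0,\qquad y_1=0,\qquad x_2=0 .
\]
Every set has class $0$. By the relative Darboux theorem, a hypersurface has
class $1$, a symplectic submanifold of codimension two has class $2$, and a
hypersurface in such a submanifold has class $3$. Smooth arcs have class $3$.
Sets of class $1$ have measure zero, and local diffeomorphisms preserve
class~$1$.

\begin{lemma}\label{l:generic}
Let $A$ be a compact subset of an open set $O$. Consider countably many pairs
$(\xi,f)$, where $\xi$ is a vector field without zeros and $f$ is a function
without critical points, each defined on an open subset of $M$. Then there are
$\psi\in\Ham(O)$, arbitrarily $C^\infty$-close to the identity, with the
following property. For every pair, for both $\chi=\psi$ and $\chi=\psi^{-1}$,
and for every $p\in A$ at which $\xi$ and $f\circ\chi$ are defined,
$\xi^j(f\circ\chi)(p)\ne0$ for some $j\ge1$.
\end{lemma}

\begin{proof}
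Let $\mathcal H$ be the Fr\'echet space of time-dependent Hamiltonians supported
in a fixed compact neighbourhood of $A$ in $O$. Fix one pair, a compact set
$A_1\subset A$ in the domain of $\xi$, and a compact set $A_2$ in the domain of
$f$. Put $J(g)=(\xi g,\dots,\xi^{2n+1}g)$. We claim that the condition
\[
J(f\circ\chi)\ne0\quad\text{on } A_1\cap\chi^{-1}(A_2)
\]
on the time-one map $\chi$ defines an open dense subset of $\mathcal H$.
Inversion of time-one maps is induced by the homeomorphism
$H_t\mapsto-H_{1-t}$ of $\mathcal H$, so the lemma then follows from Baire's
theorem.

Openness is clear. For density put $g=f\circ\chi$ and perturb $\chi$ to
$\chi\circ\phi_H$, where $\phi_H$ is the time-one map of an autonomous
$H\in\mathcal H$. The derivative of $J(g\circ\phi_H)(p)$ at $H=0$ is
$H\mapsto J(X_Hg)(p)$. Since $X_g(p)\neq0$, the germ of $X_Hg=-X_gH$ at $p$ can
be prescribed, and since $\xi(p)\ne0$, this derivative is onto $\RR^{2n+1}$. By
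compactness there is a finite-dimensional space $E$ of Hamiltonians such that
$(H,p)\mapsto J(g\circ\phi_H)(p)$ is a submersion for small $H\in E$ and $p$
near $A_1\cap\chi^{-1}(A_2)$. Its zero set has dimension $\dim E-1$, so almost
every small $H\in E$ is as required.
\end{proof}

In a Darboux cube we call the $y_1$-direction vertical. A \emph{vertical
cylinder} is a symplectic submanifold of codimension two with trivial normal
bundle that is a union of full vertical lines of the open cube.

\begin{lemma}\label{l:position}
{\rm(i)} Let $A\subset O$ be compact of class $r\le2$, and let $W$ have class
$1$. Then $A\cap\psi(W)$ has class $r+1$ for some $\psi\in\Ham(O)$ arbitrarily
close to the identity. One $\psi$ can serve finitely many sets $A$.

{\rm(ii)} Let $Q$ be a Darboux cube and let $P\subset\Int Q$ be compact of class
$3$. Then $\psi(P)$ is covered by countably many vertical cylinders for some
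$\psi\in\Ham(\Int Q)$ arbitrarily close to the identity.
\end{lemma}

\begin{proof}
(i) The case $r=0$ is trivial. Cover $W$ by countably many regular zero sets
$\{f=0\}$, and cover $A$ by countably many sets as in the definition of class
$r$. In the corresponding charts let $\xi=\partial_{y_1}$ if $r=1$ and
$\xi=\partial_{x_2}$ if $r=2$. Apply Lemma~\ref{l:generic} to all pairs
$(\xi,f)$, and put $g=f\circ\psi^{-1}$. Then $A\cap\psi(W)$ is covered by the
sets
\[
\{x_1=\xi^{j-1}g=0,\ \xi^jg\ne0\}\quad\text{or}\quad
\{x_1=y_1=\xi^{j-1}g=0,\ \xi^jg\ne0\},\qquad j\ge1,
\]
respectively. The former are symplectic of codimension two, because
$\{x_1,\xi^{j-1}g\}=\pm\xi^jg$. The latter are hypersurfaces in
$\{x_1=y_1=0\}$.

(ii) Let $F$ be the coordinate $x_1$ of $Q$, so that $X_F$ is vertical. Cover
$P$ by countably many sets $S=\{u=v=w=0\}$, where $\{u,v\}=\pm1$,
$\{u,w\}=\{v,w\}=0$ and $dw\ne0$. Apply Lemma~\ref{l:generic} to a compact
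neighbourhood of $P$ and all pairs $(X_w,F)$ and $(X_F,u)$, and transport
$P,u,v,w$ by $\psi$. Then at each point of $P\cap S$ there are $j,l\ge1$ with
$X_w^jF\ne0$ and $X_F^lu\ne0$. Let $P_{jl}$ be the set of points of $P\cap S$ at
which $j$ and $l$ are the least such exponents. By second countability it
suffices to cover a neighbourhood of each $p\in P_{jl}$ in $P_{jl}$ by one
vertical cylinder.

We first find functions $u',v'$ vanishing on $P_{jl}$ such that
\[
X_Fu'(p)=X_Fv'(p)=0\qquad\text{and}\qquad\{u',v'\}(p)\ne0 .
\]
If $j=1$, then $X_Fw(p)\ne0$, and we add suitable constant multiples of $w$ to
$u$ and $v$. If $j\ge2$, then $w'=X_w^{j-1}F$ vanishes on $P_{jl}$ and
$\{w,w'\}(p)\ne0$. The Poisson bracket at $p$ is then non-degenerate on the
four-dimensional span of $u,v,w,w'$. The linear condition $X_Ff(p)=0$ defines a
subspace of dimension at least three. Such a subspace is not isotropic, so it
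contains the desired $u',v'$.

The function $\tau=X_F^{l-1}u$ vanishes on $P_{jl}$, and $X_F\tau(p)\ne0$. Hence
near $p$ the set $\{\tau=0\}$ is a hypersurface $\Sigma$ that contains $P_{jl}$
and is transverse to the vertical. Let $\tilde u,\tilde v$ be the functions
independent of $y_1$ that agree with $u',v'$ on $\Sigma$. They have the same
differentials at $p$ as $u',v'$. Their bracket is independent of $y_1$ and
non-zero at $p$. After shrinking $\Sigma$, the set $\{\tilde u=\tilde v=0\}$ is
the required cylinder.
\end{proof}

Countable coverings will be handled by the following principle.

\begin{lemma}\label{l:sum}
Let a compact set $K\subset M$ be the union of countably many compact sets
$K_m$. Let $\mathcal F$ be a family of compact subsets of $K$ that contains
$\emptyset$. Suppose that for every $A\in\mathcal F$, the family contains all
compact subsets of some neighbourhood of $A$ in $K$, as well as all the sets
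$A\cup K_m$. Then $K\in\mathcal F$.
\end{lemma}

\begin{proof}
The intersection of a chain of compact sets not in $\mathcal F$ is not in
$\mathcal F$. If $K\notin\mathcal F$, Zorn's lemma therefore gives a minimal
compact $A\notin\mathcal F$. By Baire's theorem, some $K_m$ contains a non-empty
relatively open subset $A'$ of $A$. Then $A\setminus A'\in\mathcal F$ and
$A\subset(A\setminus A')\cup K_m\in\mathcal F$, a contradiction.
\end{proof}

\step{Step 2. Moving cubes}

The point of the next lemma is that $W$ does not depend on $L$.

\begin{lemma}\label{l:cubes}
Let $O$ be connected and open, $\Omega$ open and $K$ compact. Assume that
$K\setminus\Omega\subset O$ and
$\mu(K\setminus\Omega)<\mu\bigl((O\cap\Omega)\setminus K\bigr)$. Then there is a
compact set $W$ of class $1$ such that every compact $L\subset K\setminus W$ is
mapped into $\Omega$ by an element of $\Ham(O)$.
\end{lemma}

\begin{proof}
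A \emph{shuffle} is a symplectic embedding $T\colon M\setminus W\to M$, with $W$
compact of class $1$, that agrees on each compact subset of $M\setminus W$ with
an element of $\Ham(O)$. The composition of two shuffles, on the set where it is
defined, is a shuffle. We must find a shuffle that maps $K\setminus W$ into
$\Omega$.

Subdivide a Darboux cube in $O$ into small congruent cubes. The map that
exchanges the interiors of two adjacent small cubes by translations, and is the
identity outside them, is a shuffle. Indeed, their union is the product of a
rectangle in some $(x_i,y_i)$-plane with a cube in the other variables. By
Moser's argument, a compactly supported Hamiltonian isotopy of the open
rectangle exchanges by translations two closed squares that fill as much of its
two halves as we wish. Multiply its Hamiltonian by a cut-off function of the
other variables. Since adjacent transpositions generate all permutations, every
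permutation of the small cubes by translations is a shuffle.

Put $A=K\setminus\Omega$, and choose an open set $O'$ with closure in
$(O\cap\Omega)\setminus K$ and $\mu(O')>\mu(A)$. Any two points of $O$ lie in
the interior of a common Darboux cube in $O$, because $\Ham(O)$ acts transitively
on pairs of distinct points. By compactness, the same holds for any subset of
$A$ and any subset of $\overline{O'}$ whose diameters are less than some
$\eta>0$. Choose finitely many disjoint open subsets of $O'$ of diameter less
than $\eta$ and total volume greater than $\mu(A)$. Cut $A$ by a triangulation
of $M$ into compact pieces $A_1,\dots,A_m$. If the triangulation is fine enough,
we can distribute the pieces among these open sets. This yields disjoint open
sets $O_1,\dots,O_m\subset O'$ such that $\mu(O_i)>\mu(A_i)$ and
$A_i\cup\overline{O_i}$ lies in the interior of a Darboux cube $Q_i\subset O$.

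Subdivide $Q_i$ so finely that the small cubes meeting $A_i$ avoid
$\overline{O'}$ and are fewer than the small cubes contained in $O_i$. Let $T_i$
be a shuffle that exchanges each of the former with one of the latter and fixes
all other cubes. Follow a point $p\in K$ in the domain of
$T_m\circ\dots\circ T_1$. Since $p\notin O'$, it stays fixed until, for the first
time, it lies in a small cube of some $Q_i$ that meets $A_i$. It is then sent
into $O_i\subset\Omega$ and never moves again. If this never happens, then
$p\notin A$, so $p\in\Omega$.
\end{proof}

\step{Step 3. Sliding along submanifolds}

Consider a submanifold $N$ and a vector field $\xi$ on $N$ of one of the
following two kinds.
\begin{itemize}
\item[(a)] $N$ is the regular zero set of a function $f$ defined on an open
subset of $M$, and $\xi=X_f$.
\item[(b)] $N$ is symplectic of codimension two with trivial normal bundle, and
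$\xi$ is the Hamiltonian vector field on $N$ of a function $F\colon N\to\RR$.
\end{itemize}

\begin{lemma}\label{l:slide}
Let $Y\subset N$ and $R\subset M$ be compact. Call a compact piece of a forward
trajectory of $\xi$ a \emph{segment} if it lies in $Y$. Assume that
\begin{enumerate}
\item the durations of the segments are bounded;
\item a segment of positive duration starts at every point of $Y\setminus R$;
\item no segment starts in $R$ and ends outside $R$.
\end{enumerate}
Then for all open sets $\Omega\supset R$ and $O\supset Y\setminus R$ there is
$\phi\in\Ham(O\setminus R)$ with $\phi(Y)\subset\Omega$.
\end{lemma}

\begin{proof}
Let $Y^*$ be the set of starting points of the segments, possibly of duration
zero, that end in $Y\setminus\Omega$. It is compact by (1) and disjoint from $R$
by (3). Choose a function $h\ge0$ on $N$ with compact support in
$(N\cap O)\setminus R$ and $h=1$ on $Y^*$. Let $g_t$ be the flow of $h\xi$.
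Non-constant orbits of this flow avoid $R$, so (2) and the compactness of $Y$
give $g_t(Y)\subset Y$ for $t\ge0$. If $p\in Y$ and $g_T(p)\notin\Omega$, then
$g_t(p)\in Y^*$ for $0\le t\le T$, and this orbit is a segment of duration $T$.
By (1) we can therefore fix $T$ with $g_T(Y)\subset\Omega$. It remains to
approximate $g_T$ on $Y$ by elements of $\Ham(O\setminus R)$.

In case (a), extend $h$ to a function supported in $O\setminus R$ and in the
domain of $f$. The Hamiltonian vector field of $hf$ equals $h\xi$ on $N$, and we
are done.

In case (b), let $N_0$ be an open neighbourhood of $\supp h$ with compact closure
in $(N\cap O)\setminus R$. The symplectic neighbourhood theorem provides a
symplectically embedded product
\[
N_0\times\{z\in\mathbb C\mid |z|<2\eps\}\subset O\setminus R
\]
that meets $Y$ only in $N_0\times\{0\}$. Adding a constant to $F$, we may assume
that $F>0$ on $N_0$. Choose $\beta\ge0$ with compact support in $N_0$ and
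$\beta^2=F$ near $\supp h$. Let $\kappa>0$ satisfy $\kappa\max\beta<\eps$. The
two Hamiltonians below are to be cut off in the region $\eps<|z|<2\eps$, which
our trajectories do not enter.

For the right choice of sign, the time-one map of
$\pm\kappa\beta(p)\operatorname{Im}z$ sends $(p,0)$ to $(p,\kappa\beta(p))$. For
$p\in\supp h$ this point lies on the zero set of
\[
\Phi(p,z)=F(p)-|z|^2/\kappa^2 .
\]
On that set the Hamiltonian vector field of $h(p)\Phi(p,z)$ is $hX_\Phi$. Its
flow preserves $\Phi$ and $|z|$, and moves $p$ by $g_t$. Points with
$p\notin\supp h$ stay fixed. Hence the first map, followed by the time-$T$ map of
$h\Phi$, sends each $(p,0)$ to a point $(g_T(p),z)$ with
$|z|\le\kappa\max\beta$. For small $\kappa$ this composition maps $Y$ into
$\Omega$.
\end{proof}

\step{Step 4. Engulfing sets of class $3$}

For a subset $A$ of $M$ and a Darboux cube $Q$, let the \emph{shadow} $\sh(A)$ be
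the union of the vertical segments from the points of $A\cap Q$ down to the
bottom face of $Q$.

\begin{lemma}\label{l:bump}
Let $\Omega$ be an open set that contains the bottom face of $Q$ and its own
shadow. Let $P$ be compact of class $3$ with $P\setminus\Omega\subset\Int Q$.
Then an element of $\Ham(\Int Q)$ maps $P$ into $\Omega$.
\end{lemma}

\begin{proof}
Write $P=P_0\cup P_1$ with compact sets $P_0\subset\Omega$ and
$P_1\subset\Int Q$. By Lemma~\ref{l:position}(ii) we may assume that $P_1$ is a
countable union of compact sets $K_m$, each contained in a vertical cylinder
$N_m$. Let $R_0\subset\Omega$ be the union of $P_0$, its shadow, and a thin slab
$Q\cap\{y_1\le c\}$ along the bottom face. Let $\mathcal F$ consist of the
compact sets $A\subset P_1$ for which some $\phi\in\Ham(\Int Q)$ maps
$R_0\cup\sh(A)$ into $\Omega$. It suffices to check the hypotheses of
Lemma~\ref{l:sum}, and only the last one needs an argument.

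Given $A\in\mathcal F$ and $\phi$, put $R=R_0\cup\sh(A)$ and
$Y=\sh(K_m)\cap\{y_1\ge c\}\subset N_m$. The field $\xi=-\partial_{y_1}$ is
tangent to $N_m$, so it is the Hamiltonian vector field of $\pm x_1|_{N_m}$. As
$R$ contains the slab and its own shadow, conditions (1)--(3) of
Lemma~\ref{l:slide} hold. We obtain $\psi\in\Ham(\Int Q\setminus R)$ with
$\psi(Y)\subset\phi^{-1}(\Omega)$. Then $\phi\circ\psi$ shows that
$A\cup K_m\in\mathcal F$.
\end{proof}

\begin{proposition}\label{p:engulf}
Let $R\subset\Int R'$ be compact domains with smooth boundary such that
$R'\setminus\Int R$ is a collar $\partial R\times[0,1]$. Let $P\subset\Int R'$ be
compact of class $3$. Then for every neighbourhood of $R$, some element of
$\Ham(\Int R'\setminus R)$ maps $P$ into this neighbourhood.
\end{proposition}

\begin{proof}
Let $\rho\colon R'\to[0,1]$ be the collar coordinate, extended by $0$ on $R$.
Let $\tau<1$ be the infimum of the numbers $t$ for which $P$ can be mapped into
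$\{\rho<t\}$ by $\Ham(\Int R'\setminus R)$. Suppose that $\tau>0$.

Cover $\{\rho=\tau\}$ by the interiors of Darboux cubes
$Q_1,\dots,Q_m\subset\Int R'\setminus R$ in each of which $y_1=\rho-\tau$. Choose
functions $\beta_l\ge0$ supported in $\Int Q_l$ whose sum is at most $1$, and
equal to $1$ near $\{\rho=\tau\}$. For $0\le l\le m$ put
\[
\Omega_l=\{\rho-\delta+2\delta(\beta_1+\dots+\beta_l)<\tau\}.
\]
For small $\delta>0$ we have $\Omega_0=\{\rho<\tau+\delta\}$ and
$\Omega_m=\{\rho<\tau-\delta\}$. Moreover, $\Omega_l$ contains the bottom face of
$Q_l$ and its own shadow in $Q_l$, and
$\Omega_{l-1}\setminus\Omega_l\subset\Int Q_l$. We can map $P$ into $\Omega_0$,
and its image is again of class $3$. Applying Lemma~\ref{l:bump} $m$ times maps
it into $\Omega_m$. This contradicts the definition of $\tau$.
\end{proof}

\step{Step 5. Growing domains}

A \emph{handlebody} is a compact domain $V\subset M$ obtained from a closed ball
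by attaching finitely many $1$-handles. The complement in $V$ of a suitable point
or graph, its spine, is a product $\partial V\times(0,1]$. We fix such a product
structure. It defines nested smaller copies $V(s)$ of $V$, which we index by
their volumes $s\in(0,\mu(V)]$.

Let $G$ be a connected open set containing $V$. The pair $(G,V)$ is
\emph{admissible} if
\begin{itemize}
\item[(A)] $G$ is an open ball and $V$ is a closed ball, or
\item[(B)] $n=2$ and $\pi_1(V)\to\pi_1(G)$ is onto.
\end{itemize}
Type (B) is needed only in Section~\ref{s:three}. A \emph{$V$-domain} is a set
$\phi(\Int V(s))$ with $\phi\in\Ham(G)$ and $s<\mu(V)$. An \emph{enlargement} of
a $V$-domain $\Omega$ is a $V$-domain containing $\overline\Omega$. Something can
be achieved \emph{at small cost} if it can be achieved by enlargements that
increase the volumes by less than any prescribed positive amount.

\begin{proposition}\label{p:grow}
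Let $(G,V)$ be admissible, $\Omega$ a $V$-domain, $K\subset G$ compact, and
$\mu(\Omega)+\mu(K)<t<\mu(V)$.

{\rm(i)} If $K$ has class $r\le2$, there is a compact set $K'\subset K$ of class
$r+1$ such that every compact subset of $K\setminus K'$ lies in an enlargement of
$\Omega$ of volume $t$.

{\rm(ii)} If $K$ has class $3$ and the pair has type {\rm(A)}, then $K$ lies in
an enlargement of $\Omega$ of volume $t$.
\end{proposition}

\begin{proof}
Replacing $V$ by $\phi(V)$, we may assume that $\Omega=\Int V(s)$.

(i) Choose $s'>s$ and a compact neighbourhood $K^+\subset G$ of $K$ with
$s'+\mu(K^+)<t$. The set $O=G\setminus V(s')$ is connected, since
$\partial V(s')$ is. As $\mu(K^+)<t-s'=\mu(O\cap\Int V(t))$,
Lemma~\ref{l:cubes} applies to $O$, $\Int V(t)$ and $K^+$ and yields a set $W$.
By Lemma~\ref{l:position}(i) there is $\psi\in\Ham(G)$ such that
$K'=K\cap\psi(W)$ has class $r+1$, while $\psi^{-1}(K)\subset K^+$ and
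$\psi^{-1}(V(s))\subset V(s')$. For compact $L\subset K\setminus K'$, some
$\phi\in\Ham(O)$ maps $\psi^{-1}(L)$ into $\Int V(t)$. The $V$-domain
$\psi\phi^{-1}(\Int V(t))$ contains $V(s)\cup L$.

(ii) By the disc theorem, a diffeomorphism $G\to\RR^{2n}$ maps $R=V(s)$ onto the
unit ball. Let $R'$ be the preimage of a large concentric ball.
Proposition~\ref{p:engulf} gives $\phi\in\Ham(G\setminus R)$ with
$\phi(K)\subset\Int V(t)$. Take $\phi^{-1}(\Int V(t))$.
\end{proof}

Call an open ball \emph{full} if its complement has class $1$. For a Morse
function with a single local minimum, the basin of this minimum is a full ball,
because the basins of the other critical points are submanifolds of positive
codimension. By the disc theorem, every closed ball lies in a full ball.

\begin{lemma}\label{l:relocate}
Let $U$ and $G$ be connected open sets of volume greater than $v>0$. Then for
some $\phi\in\Ham(M)$ the set $G\cap\phi(U)$ contains a closed ball of volume
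greater than $v$.
\end{lemma}

\begin{proof}
Call a closed ball \emph{big} if its volume exceeds $v$. Choose big balls
$D\subset U$ and $D'\subset G$, a full ball $E\supset D$, and an isotopy $f_\tau$
of $M$ from the identity to a map with $f_1(D)=D'$. Each $f_\tau(E)$ has full
measure and so contains a big ball, which also lies in $f_{\tau'}(E)$ for $\tau'$
near $\tau$. Hence there are big balls $D=D_0,\dots,D_m=D'$ such that
$D_i\cup D_{i+1}$ lies in an open ball $E_i$ for each $i$.

We show by induction that $D_i$ contains a big ball $V$ lying in a Hamiltonian
image of $U$. Given such a $V$, the pair $(E_i,V)$ has type (A). Choose a big
ball $K\subset\Int D_{i+1}$ with $\mu(K)<\mu(V)$, and apply
Proposition~\ref{p:grow}(i) to $K$ and a very small $V$-domain. Since $K'$ is a
compact null set, we find finitely many disjoint closed balls in $K$, of total
volume greater than $v$, that lie in one $V$-domain. Join them by disjoint arcs
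in $\Int D_{i+1}$ along a tree. By Proposition~\ref{p:grow}(ii), an enlargement
contains these arcs too. Thickening the arcs gives a big ball in $D_{i+1}$ that
lies in a $V$-domain, and hence in a Hamiltonian image of $U$.
\end{proof}

\step{Step 6. The covering}

Let $U_1,\dots,U_k$ be as in Theorem~\ref{t:2}, with $k\ge4$. Since $k\ge\B(M)$,
the manifold is covered by $k$ closed balls, and hence by full balls
$G_1,\dots,G_k$. Put $Z_j=M\setminus G_j$ and $Z_J=\bigcap_{j\in J}Z_j$. We
perturb $G_2,\dots,G_k$ one after the other by means of
Lemma~\ref{l:position}(i), so that they still cover $M$ and
\[
Z_J\ \text{ has class }\ \min\{|J|,3\}\qquad\text{for all } J\ne\emptyset .
\]
Choose $0<v_j<\mu(U_j)$ with $\sum v_j>\mu(M)$. By Lemma~\ref{l:relocate} we may
assume that $G_j\cap U_j$ contains a closed ball $V_j$ with $\mu(V_j)>v_j$. It
suffices to cover $M$ by one $V_j$-domain $\Omega_j$ for each $j$. We start with
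domains of very small volume and enlarge them finitely many times. Whatever has
been covered stays covered.

\smallskip
\noindent{\it Claim. Let $K$ be compact of class $r\in\{1,2,3\}$ and contained in
$G_j$ for $4-r$ indices $j$. Then $K$ can be covered at small cost, by enlarging
only the domains with these indices.}

\smallskip
For $r=3$ this is Proposition~\ref{p:grow}(ii). For $r<3$, apply
Proposition~\ref{p:grow}(i) to one of the indices $j$ to obtain $K'$. By downward
induction, the other $3-r$ domains can be enlarged at small cost so as to cover
$K'$. The part of $K$ that they leave uncovered is a compact subset of
$K\setminus K'$, and we cover it by enlarging $\Omega_j$. As $\mu(K)=0$, the cost
is small. This proves the claim.

\smallskip
We now cover the sets $Z_J$ in order of decreasing $|J|\ge1$. For $|J|=k$ the set
is empty. Let $|J|<k$, and suppose that $Z_{J\cup\{j\}}$ is covered for all
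$j\notin J$. The uncovered part of $Z_J$ is then compact, has class
$r=\min\{|J|,3\}$, and lies in $G_j$ for all $j\notin J$. Since $k\ge4$, there are
at least $4-r$ such indices, and the claim applies. Thus
$Z_1\cup\dots\cup Z_k$ is covered at small cost.

What remains is a compact subset of $G_1\cap\dots\cap G_k$. Write it as a union
of compact sets $K_j$ with $\mu(K_j)\le v_j$, and treat these in turn. So far
$\Omega_j$ has been enlarged only at small cost, so we can arrange that
$\mu(\Omega_j)+\mu(K_j)<\mu(V_j)$. Proposition~\ref{p:grow}(i) gives a set
$K_j'\subset K_j$ of class $1$. By the claim, three other domains cover $K_j'$ at
small cost, and an enlargement of $\Omega_j$ covers the rest of $K_j$. After this
$\Omega_j$ is again enlarged only at small cost. When all $K_j$ have been
treated, $M$ is covered. \qed

\section{Proof of Theorem~\ref{t:2} for $k=3$}\label{s:three}

\noindent
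If $k=3$ in Theorem~\ref{t:2}, then $n=2$ and $\cat M=3$ by \eqref{e:cat}.
Dranishnikov, Katz and Rudyak \cite[Theorem~4.1]{DKR} proved that a closed
connected manifold of dimension at least three with $\cat M\le3$, in our
normalization, has free fundamental group. It therefore suffices to prove the
following statement.

\begin{proposition}\label{p:free}
Let $n=2$ and let $\pi_1(M)$ be free. If $U_1,U_2,U_3$ are non-empty connected
open sets of total volume greater than $\mu(M)$, then Hamiltonian images of these
sets cover $M$.
\end{proposition}

We now have only two colours for the walls, instead of three. To compensate,
each of the two will cover a graph in the wall. Throughout this section $n=2$.

\step{Step 1. Graphs}

\begin{lemma}\label{l:arcs}
Let $R$ be a handlebody in a connected open set $G$. Let $P$ be a finite disjoint
union of arcs, properly embedded in $G\setminus\Int R$, each of which is
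homotopic in $G$, with fixed ends, to a path in $R$. Then for every neighbourhood
of $R$, some element of $\Ham(G\setminus R)$ maps $P$ into this neighbourhood.
\end{lemma}

\begin{proof}
The spine of $R$ has codimension at least three. The paths and the homotopies can
therefore be pushed off the spine, and then off $\Int R$. Hence $P$ is homotopic
in $G\setminus\Int R$, relative to a neighbourhood of its ends, to a union of
disjoint arcs in $\Int R''$, where $R''\subset G$ is $R$ with a collar attached.
In dimension four, general position turns a homotopy of arcs into an isotopy. So
there is a diffeomorphism $f$ of $G$, equal to the identity near $R$, with
$P\subset\Int f(R'')$. Apply Proposition~\ref{p:engulf} with $R'=f(R'')$.
\end{proof}

\begin{lemma}\label{l:graph}
Let $(G,V)$ have type {\rm(B)}, and let $\Lambda\subset G$ be a finite graph with
smooth edges. Then every $V$-domain can be enlarged at small cost so as to
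contain $\Lambda$.
\end{lemma}

\begin{proof}
We may assume that the domain is $\Int V(s)$. Let $s<t<\mu(V)$. After applying an
element of $\Ham(G\setminus V(s))$ to $\Lambda$, all vertices lie in $\Int V(t)$.
Choose $s'\in(s,t)$ such that they lie in $\Int V(s')$ and $\partial V(s')$ is
transverse to the edges. By (B), Lemma~\ref{l:arcs} applies to $R=V(s')$ and
$P=\Lambda\setminus\Int R$. Altogether some $\phi\in\Ham(G\setminus V(s))$ maps
$\Lambda$ into $\Int V(t)$, and we take $\phi^{-1}(\Int V(t))$.
\end{proof}

\step{Step 2. Covering hypersurfaces with two colours}

\begin{proposition}\label{p:two}
For $j=1,2$ let $(G_j,V_j)$ have type {\rm(B)}, and let $\Omega_j$ be a
$V_j$-domain. Then every compact set $K\subset G_1\cap G_2$ of class $1$ can be
covered at small cost by enlarging $\Omega_1$ and $\Omega_2$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l:sum} to the family of compact subsets of $K$ that can be
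covered by enlargements increasing the volumes by less than a given $\eps$. This
reduces us to the case where $K$ lies in the hyperplane $\{x_1=0\}$ of one
Darboux chart in $G_1\cap G_2$. We view this hyperplane as $\RR^3$ with the
maximum norm, with horizontal coordinates $x_2,y_2$ and vertical coordinate
$y_1$.

Let $C_j^0=\overline{\Omega_j}$, and let $C_j^1\subset C_j^2$ be the closures of
two successive enlargements of small cost. Choose $\delta>0$ so small that the
$3\delta$-neighbourhood of $K$ lies in the chart, and that each of its subsets of
diameter at most $\delta$ that meets $C_j^i$ is contained in $C_j^{i+1}$, for
$i=0,1$. Consider the two dual cubical grids with vertices $\delta\ZZ^3$ and
$\delta(\ZZ+\frac12)^3$, and give them the colours $1$ and $2$. Keep only the
cubes at distance at most $\delta$ from $K$. Let $\Lambda_j$ be the union of the
edges of colour $j$. By a \emph{square} we mean a horizontal face of a cube.

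\smallskip
\emph{The edges.}
By Lemma~\ref{l:graph} there are $V_j$-domains
$\Omega_j^*\supset C_j^2\cup\Lambda_j$ whose volumes exceed $\mu(\Omega_j)$ by as
little as we wish. Fix $\eta<\delta/4$ such that the closed $\eta$-neighbourhood
$\Theta_j$ of $\Lambda_j$ in $\RR^3$ lies in $\Omega_j^*$, for both $j$. From now
on we only move $\Omega_j^*$ by Hamiltonian diffeomorphisms supported in the
chart.

\smallskip
\emph{The squares.}
For a square $\sigma$, let $\sigma^\circ$ be $\sigma$ with the open concentric
square of side $2\eta$ removed. We claim that $\Omega_j^*$ can be moved so as to
contain $C_j^1$, $\Theta_j$ and all sets $\sigma^\circ$ of colour $j$.

The squares of colour $j$ that meet $C_j^1$ already lie in $\Omega_j^*$. For each
of the others, cut $\sigma^\circ$ into two closed halves by a line through the
centre, and treat the halves $Y$ one at a time. Let $R$ be the union of $C_j^1$,
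$\Theta_j$, the squares of colour $j$ meeting $C_j^1$, and the halves already
treated. Let $N$ be an open horizontal neighbourhood of $\sigma$, slit along a
ray from the centre that avoids $Y$. This is a symplectic surface on which the
polar angle is a function. Up to sign, its Hamiltonian vector field $\xi$ points
radially outwards. The set $R\cap Y$ consists of a strip of width $\eta$ along
$\partial\sigma$ and possibly two full radial segments. Hence
Lemma~\ref{l:slide} applies and gives a map $\phi$ that fixes $R$ and takes $Y$
into $\Omega_j^*$. We replace $\Omega_j^*$ by $\phi^{-1}(\Omega_j^*)$, which
contains $R\cup Y$. This proves the claim.

\smallskip
\emph{The rest.}
The horizontal planes of the two grids alternate at distance $\delta/2$. A
\emph{strut} is a vertical segment that joins two consecutive planes and meets
$K$. It has one end of each colour. The centre of a square is the midpoint of a
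vertical edge of the other grid. Therefore:
\begin{equation}\label{e:strut}
\text{a strut lies in $\Theta_{3-j}$ unless its end of colour $j$ lies in some
$\sigma^\circ$ of colour $j$.}
\end{equation}
Put $L=K\setminus\Omega_2^*$. Let $R$ be the union of $C_1^0$, the struts meeting
$C_1^0$, the struts contained in $\Theta_1$, and the sets $\sigma^\circ$ of colour
$1$. This is a compact subset of $\Omega_1^*$, and it contains a strut as soon as
it contains an interior point of that strut.

Fix the closed slab between two consecutive planes. Let $Y$ be the union of the
vertical segments from the points of $L$ in this slab to the plane of colour $1$.
A strut that meets $L$ is not contained in $\Theta_2$, so by \eqref{e:strut} its
end of colour $1$ lies in $R$. If its end of colour $2$ lies in $L$, then by
\eqref{e:strut} the whole strut lies in $\Theta_1$, and hence in $R$. It follows
that $Y\setminus R$ lies in the open slab, and that conditions (1)--(3) of
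Lemma~\ref{l:slide} hold for $N=\{x_1=0\}$ and the vertical field
$\xi=\pm X_{x_1}$ pointing to the plane of colour $1$. We obtain a map that fixes
$R$, takes $Y$ into $\Omega_1^*$, and is supported in the part of the chart where
$y_1$ lies strictly between the two levels.

The maps belonging to different slabs have disjoint supports. Their product
$\phi$ fixes $R$ and takes $L$ into $\Omega_1^*$. Thus $\phi^{-1}(\Omega_1^*)$ and
$\Omega_2^*$ are enlargements of $\Omega_1$ and $\Omega_2$ that cover $K$.
\end{proof}

\step{Step 3. The covering}

We prove Proposition~\ref{p:free}. The use of parallel hypersurfaces below is in
the spirit of Dranishnikov's estimates of the category \cite{Dr}.

Choose a map $g$ from $M$ to a wedge of circles that induces an isomorphism on
$\pi_1$ and is transverse to the midpoints of the circles. Their preimage $Z'$ is
a closed two-sided hypersurface, possibly empty. Let $X$ be its dual graph, with
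a vertex for each component of $M\setminus Z'$ and an edge for each component of
$Z'$. Up to homotopy $g$ factors through the natural map $M\to X$, which is
therefore injective on $\pi_1$. Let $Z$ be the union of the components of $Z'$
that correspond to the edges outside a maximal tree. Then $M\setminus Z$ is
connected and is mapped to a contractible subset of $X$. Hence all its loops are
contractible in $M$. Let $Z_1,Z_2,Z_3$ be disjoint parallel copies of $Z$, and
put $G_j=M\setminus Z_j$.

Choose $0<v_j<\mu(U_j)$ with $\sum v_j>\mu(M)$. By Lemma~\ref{l:relocate} we may
assume that $G_j\cap U_j$ contains a closed ball $D_j$ of volume greater than
$v_j$. Attach to $D_j$ finitely many disjoint arcs in $G_j$ that generate
$\pi_1(G_j)$. They are homotopic into $D_j$ within $M$. By Lemma~\ref{l:arcs}
with $G=M$, we may replace $U_j$ by a Hamiltonian image that contains $D_j$ and
these arcs. Thickening the arcs gives a handlebody $V_j\subset G_j\cap U_j$ such
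that $(G_j,V_j)$ has type (B) and $\mu(V_j)>v_j$.

Start with very small $V_j$-domains $\Omega_j$. Each $Z_j$ lies in both sets
$G_i$ with $i\ne j$, so Proposition~\ref{p:two} covers $Z_1\cup Z_2\cup Z_3$ at
small cost. The uncovered set is a union of compact sets
$K_j\subset G_1\cap G_2\cap G_3$ with $\mu(K_j)\le v_j$. For each $j$ in turn,
Proposition~\ref{p:grow}(i) gives a set $K_j'\subset K_j$ of class $1$. The other
two domains cover $K_j'$ at small cost by Proposition~\ref{p:two}, and an
enlargement of $\Omega_j$ covers the rest of $K_j$. This proves
Proposition~\ref{p:free}, and with it Theorems~\ref{t:2} and~\ref{t:1}. \qed

\begin{proof}[Proof of Proposition~\ref{p:1}]
If $\cat M<\B(M)$, then $\cat M=3$, as recalled in the introduction, and so
$\pi_1(M)$ is free. Proposition~\ref{p:free}, applied to three copies of a full
ball, gives $\B(M)\le3$. This is a contradiction.
\end{proof}

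\section{Variations}\label{s:var}

\noindent
We keep the assumption $n\ge2$. Theorem~\ref{t:2} first of all decides which
collections of balls can cover $M$.

\begin{corollary}\label{c:sizes}
Let $a_1\ge\dots\ge a_k>0$. Then $M$ is a union of $k$ Darboux balls of
capacities $a_1,\dots,a_k$ if and only if $B^{2n}(a_1)$ embeds symplectically
into $M$, $k\ge\B(M)$, and $a_1^n+\dots+a_k^n>n!\,\mu(M)$.
\end{corollary}

\begin{proof}
The conditions are clearly necessary. For the converse, apply Theorem~\ref{t:2}
to concentric balls in a Darboux ball of capacity $a_1$.
\end{proof}

Section~3 of \cite{RS} introduces three more covering numbers. The number
$\mathrm{S}_{\mathrm B}^=$ counts Darboux balls of one and the same capacity. The
number $\mathrm S$ counts symplectic images of bounded domains in $\RR^{2n}$ that
are diffeomorphic to a ball. The number $\mathrm S_{\rm dis}$ counts such images
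that can be displaced by an autonomous Hamiltonian flow. It is shown there that
$\B\le\mathrm S\le\mathrm S_{\rm dis}\le2n+1$, and it is asked whether
$\mathrm{S}_{\mathrm B}^==\SB$ and whether $\mathrm S=\B$.

\begin{corollary}
We have $\mathrm{S}_{\mathrm B}^=(M,\omega)=\SB(M,\omega)$ and
$\mathrm S(M,\omega)=\mathrm S_{\rm dis}(M,\omega)=\B(M)$.
\end{corollary}

\begin{proof}
The covering that proves Theorem~\ref{t:1} consists of balls of equal capacity.
By \cite[Proposition~3.8]{RS}, there are sets $U$ of the kind counted by
$\mathrm S_{\rm dis}$ with $\mu(U)>\mu(M)/2-\eps$ for any $\eps>0$. Hamiltonian
images of $U$ are of the same kind. Since $\B(M)\ge3$, Theorem~\ref{t:2} applies
to $\B(M)$ copies of $U$ when $\eps$ is small.
\end{proof}

\section{Examples}\label{s:ex}

\noindent
In each case below, the values of $\B$ and $\Gamma$ are taken from
\cite[Section~5]{RS} or from \cite{MP}.

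\medskip
\noindent{\bf 1. Ruled $4$-manifolds.}
Write $\Sigma_g(a)$ for the closed surface of genus $g$ and area $a$, and
$S^2(a)=\Sigma_0(a)$. Then
\begin{align*}
\SB\bigl(S^2(a)\times S^2(b)\bigr)&=\lfloor 2a/b\rfloor+1 &&\text{for } a\ge b,\\
\SB\bigl(\Sigma_g(a)\times S^2(b)\bigr)&=\max\{4,\lfloor 2a/b\rfloor+1\}
&&\text{for } g\ge1 .
\end{align*}
For $a/b<2$, the results of \cite{RS} left two or three possible values. In
particular, three Darboux balls cover the product of two equal spheres. For the
nontrivial bundles with the forms $\omega_{ab}$ of \cite{RS}, the value is
$\max\{3,\lfloor 2a/b\rfloor+1\}$ if $g=0$ and $\max\{4,\lfloor 2a/b\rfloor+1\}$
if $g\ge1$.

\medskip
\noindent{\bf 2. Projective spaces.}
Give $\CP^n$, $n\ge2$, the Fubini--Study form for which a line has area $1$. Its
standard atlas consists of $n+1$ Darboux balls of capacity $1$. By
Corollary~\ref{c:sizes}, $n+1$ Darboux balls of capacity $a\le1$ can cover
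$\CP^n$ exactly when $a>(n+1)^{-1/n}$.

\medskip
\noindent{\bf 3. Hermitian symmetric spaces.}
Let $M$ be a Hermitian symmetric space of compact type and complex dimension $n$,
with its K\"ahler form normalized as in \cite{MP}. Let $d$ be the degree of the
associated projective embedding. Then $\B(M)=n+1$ and $\Gamma=d+1$, so
\[
\SB=\max\{n,d\}+1 .
\]
This gives $n+1$ for the quadric of complex dimension $n\ge2$ and for
$\CP^1\times\CP^{n-1}$, and $7$ for $\CP^2\times\CP^2$. For the two Grassmannians
left open in \cite{RS}, it gives $\SB(G_{2,4})=5$ and $\SB(G_{2,5})=7$.

\end{document}
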